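\documentclass[12pt,leqno,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}

\newcommand{\bR}{{\mathbb R}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\setminus}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title[Gradients without versal deformations]{Gradient germs without versal deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a negative answer to Thom's problem on the existence of finite-parameter topologically versal deformations of gradient germs of finite multiplicity. In dimension at least four, no germ of sufficiently high order has such a deformation, whatever the metric, even if only polynomial deformations of the potential are to be induced. In dimension three there is a counterexample with Milnor number $8$.
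\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

A function germ with finite Milnor number has a versal deformation with finitely many parameters, and this theorem is the basis of elementary catastrophe theory. The models of Thom \cite{Th} are however gradient dynamical systems, and the phase portrait of a gradient carries more information than its potential. One is thus led to the following problem.

\smallskip
\noindent
\textbf{\emph{Question 1}}. \emph{Let $f:(\bR^n,0)\to(\bR,0)$ have a critical point with finite Milnor number, and let $g$ be a Riemannian metric. Does $-\grad_g f$ have a finite-parameter deformation from which all its gradient deformations are induced, up to topological equivalence?}

\smallskip

The expectation that gradients have a finite unfolding theory goes back to Thom. We refer to \cite{Kh2} and \cite[Ch.~2]{AGLV} for its history. For germs of corank one, the problem reduces to one variable on a centre manifold. In \emph{corank two}, Guckenheimer \cite{Gu} showed that the gradient of a versal deformation of $f$ need not be versal, because of saddle connections. This does not exclude a versal deformation with more parameters. The generic gradient deformations of the umbilics $D_4^{\pm}$ were then described by Vegter \cite{Ve} and Khesin \cite{Kh1}. To our knowledge, \emph{Question 1} has remained open in general.

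In the \emph{global setting}, generic families of gradients on a closed manifold are structurally stable if they have one parameter, by Palis and Takens \cite{PT}, or two parameters, by Dias Carneiro and Palis \cite{CP}. With many parameters this fails, since Takens \cite{Ta} found a numerical modulus of topological equivalence for gradients. Finitely many moduli are no obstacle to versality, as they can be added to the parameters. Functional invariants are known for families of vector fields on the sphere \cite{IKS}. They come from separatrices which wind around polycycles, and gradients have no polycycles.

\medskip

Since our answer is negative, we work with a very weak notion of versality. ``Smooth'' means $C^\infty$. Let $X$ and $Y$ be smooth vector fields on open sets $U,V\subset\bR^n$. An \emph{orbit embedding} $h:(U,X)\to(V,Y)$ is a homeomorphism of $U$ onto an open subset of $V$ such that $h$ and $h^{-1}$ send zeros to zeros and oriented orbit segments to oriented orbit segments.

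\begin{definition}\label{d:versal}
A \emph{gradient deformation} of $X=-\grad_g f$ is a family $X_\lambda=-\grad_g f_\lambda$, where $f_\lambda(x)$ is smooth near $(0,0)\in\bR^n\times\bR^l$ and $f_0=f$.

Let $Y_u$, $u\in(\bR^k,0)$, be a family of smooth vector fields on an open set $V\subset\bR^n$. We say that $X_\lambda$ is \emph{induced from $Y_u$} if there are a neighbourhood $U$ of $0\in\bR^n$ and a continuous map germ $u:(\bR^l,0)\to(\bR^k,0)$ such that, for every small $\lambda$, there is an orbit embedding
\[ h_\lambda:(U,X_\lambda)\to(V,Y_{u(\lambda)}). \]
The family $Y_u$ is \emph{versal} for $X$ if every gradient deformation of $X$ is induced from it.
\end{definition}

We do not ask that $h_\lambda$ be continuous in $\lambda$, nor that the $Y_u$ be gradients, and we do not deform the metric. Changing any of these conventions makes versality harder to achieve, so the theorems below hold for those variants too.

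A single counterexample to \emph{Question 1} might be due to an accident, such as a symmetry, which never occurs in generic families. For catastrophe theory the relevant problem is therefore:

\smallskip
\noindent
\textbf{\emph{Question 2}}. \emph{Does a finite-parameter versal family exist at least for all pairs $(f,g)$ outside a set of infinite codimension?}

\smallskip

Our main result answers both questions.

\begin{theorem}\label{t:main}
For every $n\ge4$ there is an integer $r=r(n)$, and for every $k$ there is an integer $D=D(n,k)$, with the following property. Let $g$ be any smooth metric near $0\in\bR^n$, and let $f$ be any smooth germ whose $r$-jet at $0$ vanishes. Then the gradient deformation with potentials
\begin{equation}\label{eq:poly}
 f_\lambda(x)=f(x)+\sum_{|\beta|\le D}\lambda_\beta x^\beta
\end{equation}
is not induced from any $k$-parameter family.

In particular, $-\grad_g f$ has no versal family with finitely many parameters.
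\end{theorem}

The counterexamples thus contain a set of finite codimension. Since \eqref{eq:poly} is a polynomial deformation, the conclusion holds in the smooth, the analytic and the polynomial categories alike. By using a symmetry and smooth deformations, we also reach dimension three with an explicit germ.

\begin{theorem}\label{t:three}
Let $n\ge3$ and $f=x^3+y^3-xz^2+x_4^2+\cdots+x_n^2$, a germ with Milnor number $8$. For the Euclidean metric, $-\grad f$ has no versal family with finitely many parameters.
\end{theorem}

We do not compute $r(n)$. We make no claim about \emph{Question 1} for $n=2$, nor about \emph{Question 2} for $n\le3$.

The proof of Theorem \ref{t:main} rests on a configuration of finite codimension, which we call a \emph{relay} (Definition \ref{d:relay}), and which gives a single gradient field infinitely many moduli. Both unstable orbits of a saddle $p$ end at a saddle $q$. Each of them assigns to an orbit entering $p$ an orbit leaving $q$, in a topologically invariant way. An arc of orbits entering $p$ then defines a local map of the circle of orbits leaving $q$ into itself. Two such arcs produce a pair of contractions with overlapping images, and this leaves almost no freedom to a topological equivalence (Theorem \ref{t:rigid}).

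The idea of extracting invariants from the orbits which pass near a non-transverse saddle connection is due to Palis \cite{Pa} and, for gradients, to Takens \cite{Ta}, whose paper is the closest earlier work. Overlapping contractions are familiar from the blenders of Bonatti and D\'{\i}az \cite{BD}.

The steps of the proof are the following:
\begin{equation*}
\framebox{\scriptsize $j^rf(0)=0$}\Longrightarrow
\framebox{\scriptsize relays near $0$}\Longrightarrow
\framebox{\scriptsize rigid families of any dimension}\Longrightarrow
\framebox{\scriptsize no versal family}
\end{equation*}

\section{Rigid families and induced deformations}\label{s:rigid}

The maps $h_\lambda$ of Definition \ref{d:versal} are arbitrary. We first show that it is enough to study equivalences which are close to the identity.

\begin{definition}\label{d:rigid}
Let $X_w$ be smooth vector fields on an open set $\Omega\subset\bR^n$, where $w$ runs through a closed $N$-dimensional cube $W$. Let $O$ be an open set with compact closure in $\Omega$. The family is \emph{rigid on $O$} if the following holds: whenever $w_j\to w$ in $W$ and there are orbit embeddings $H_j:(O,X_w)\to(\Omega,X_{w_j})$ converging uniformly to the inclusion, we have $w_j=w$ for all large $j$.
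\end{definition}

Rigidity passes to smaller cubes, and is not affected by shrinking $\Omega$ around $\overline O$.

\begin{lemma}\label{l:count}
Let $X_w$ be rigid on $O$, let $U\subset\Omega$ be an open neighbourhood of $\overline O$, and let $Y$ be a smooth vector field on $V\subset\bR^n$. The set of those $w$ for which there is an orbit embedding $h_w:(U,X_w)\to(V,Y)$ is countable.
\end{lemma}

\begin{proof}
Choose one $h_w$ for each such $w$. With the topology of locally uniform convergence, $W\times C(U,\bR^n)$ is separable and metrizable. If the set of pairs $(w,h_w)$ is uncountable, it has a non-isolated point. We then get $w_j\to w$ with $w_j\ne w$ and $h_{w_j}\to h_w$.

Fix a small $\delta>0$. For $x\in\overline O$, the map $h_w$ has degree $\pm1$ on the ball $B(x,\delta)$ at the value $h_w(x)$. The distance from $h_w(x)$ to $h_w(\partial B(x,\delta))$ has a positive lower bound independent of $x$. Hence for large $j$, and for all $x\in\overline O$, the map $h_{w_j}$ takes the value $h_w(x)$ in $B(x,\delta)$. It follows that the orbit embeddings $H_j=h_{w_j}^{-1}\circ h_w$ are defined on $O$ for large $j$ and converge uniformly to the inclusion. This contradicts the rigidity.
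\end{proof}

\begin{proposition}\label{p:crit}
Let $X_\lambda$ be a gradient deformation. Suppose that for every $\delta>0$ there is a continuous map $w\mapsto\lambda(w)$ from an $N$-dimensional cube to $\{|\lambda|<\delta\}$ such that $X_{\lambda(w)}$ is rigid on an open subset of $B(0,\delta)$. Then $X_\lambda$ is not induced from any family with $k<N$ parameters.
\end{proposition}

\begin{proof}
Suppose that it is, let $U$ and $u$ be as in Definition \ref{d:versal}, and take $\delta$ small. By Lemma \ref{l:count}, the continuous map $w\mapsto u(\lambda(w))$ from the cube to $\bR^k$ has countable fibres. These have topological dimension at most $0$.

By a theorem of Hurewicz \cite[Theorem VI 7]{HW}, if a compact metric space has a continuous map to $\bR^k$ whose fibres have dimension at most $0$, then its dimension is at most $k$. Thus $N\le k$, a contradiction.
\end{proof}

\section{Transit along a saddle connection}\label{s:transit}

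Let $X=-\grad_gF$ on an open subset of $\bR^n$, with local flow $X^t$. The stable and unstable manifolds of a non-degenerate critical point $p$ are denoted by $W^s(p)$ and $W^u(p)$. The index of $p$ is $\dim W^u(p)$.

\begin{remark}\label{r:embedded}
Near any of its points $a$, the manifold $W^u(p)$ coincides with the image of the local unstable manifold by some $X^T$. Indeed, the backward orbit of a point near $a$ comes very close to $p$. If it is not then on the local unstable manifold, it goes on above the level $F(p)$, and so cannot converge to $p$. The same $T$ and the same neighbourhood of $a$ work for all nearby pairs $(g,F)$. The analogous statement holds for $W^s(p)$.
\end{remark}

\subsection{Radial saddles}\label{ss:radial}

We say that $p$ is \emph{radial on the stable side} if all the negative eigenvalues of $DX(p)$ are equal, say to $-\kappa$. Choose coordinates $(y,v)$ centred at $p$ in which the local stable manifold is $\{v=0\}$ and the local unstable manifold is $\{y=0\}$. Since $DX(p)$ is self-adjoint, we can do this so that $X$ reads
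\begin{equation}\label{eq:local}
 \dot y=-\kappa y+M(y,v)\,y,\qquad \dot v=\Delta v+M'(y,v)\,v,
\end{equation}
where $M,M'$ are smooth matrices vanishing at $0$ and $\Delta$ has positive definite symmetric part. We call such coordinates \emph{adapted}. In a small box $Q=\{|y|\le\delta,\ |v|\le\delta\}$, the norm $|y|$ decreases and the norm $|v|$ increases along the orbits, both at uniform exponential rates.

\begin{lemma}\label{l:radial}
If the box $Q$ is small enough, then:
\begin{enumerate}
\item[\rm(a)] The limit $\xi(a)=\lim_{t\to+\infty}e^{\kappa t}y(X^ta)$ exists for all $a\in W^s(p)$. The map $\xi$ is a $C^1$ diffeomorphism onto a neighbourhood of $0$ in the $y$-space, and $\xi(X^ta)=e^{-\kappa t}\xi(a)$. In particular, it identifies the orbits in $W^s(p)\m\{p\}$ with the rays from the origin.
\item[\rm(b)] Along an orbit segment in $Q$ from $(y_0,v_0)$ to $(y_1,v_1)$, with $y_0\neq0$, the direction $y/|y|$ traces a path of length at most $C(|y_0|+|v_1|)$, where $C$ does not depend on the segment.
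\end{enumerate}
\end{lemma}

\begin{proof}
(a). This is the classical linearization formula, cf.\ \cite{St}. Let $R(y)=M(y,0)y=O(|y|^2)$. On $Q\cap\{v=0\}$, the solution $y(t)$ and its derivative with respect to $y(0)$ are $O(e^{-3\kappa t/4})$. In the formula
\begin{equation}\label{eq:xi}
 \xi=y(0)+\int_0^\infty e^{\kappa t}R(y(t))\,dt,
\end{equation}
the integrand and its derivative are therefore $O(e^{-\kappa t/2})$. So $\xi$ is $C^1$ and its derivative at $p$ is the identity. The relation $\xi\circ X^t=e^{-\kappa t}\xi$ is clear from the definition, and it gives the other assertions.

(b). The speed of $y/|y|$ is at most $\|M(y,v)\|=O(|y|+|v|)$. By the exponential estimates, $\int|y|\,dt=O(|y_0|)$ and $\int|v|\,dt=O(|v_1|)$.
\end{proof}

\subsection{The transit map}\label{ss:transit}

From now on $p$ has index $1$ and is radial on the stable side, so that $y\in\bR^{n-1}$ and $v\in\bR$. Let $q$ be a critical point of index $2$ which is \emph{radial on the unstable side}, that is, the two positive eigenvalues of $DX(q)$ have a common value $\kappa'$.

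We apply \S\ref{ss:radial} to $-X$ at $q$. This gives adapted coordinates $(z,v')$ with $z\in\bR^2$, in which the local stable manifold of $q$ is $\{z=0\}$. It also gives a map $\zeta:W^u(q)\to\bR^2$ which identifies the orbits leaving $q$ with the rays of $\bR^2$.

Let $\gamma$ be an orbit from $p$ to $q$. Consider the solutions of the variational equation along $\gamma$, modulo the solution $\dot\gamma$. For $t\ll0$ such a class is determined by its $y$-component $\hat y$, and
\begin{equation}\label{eq:var}
 \frac{d}{dt}\bigl(e^{\kappa t}\hat y\bigr)=M(0,v(t))\,e^{\kappa t}\hat y .
\end{equation}
As $M(0,v(t))$ decays exponentially when $t\to-\infty$, the limit of $e^{\kappa t}\hat y(t)$ exists and identifies the space of classes with $\bR^{n-1}$. In the same way, the $z$-component $\hat z$ is defined for $t\gg0$, and $e^{-\kappa't}\hat z(t)$ has a limit. We obtain a surjective linear map
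\begin{equation}\label{eq:A}
 A_\gamma:\bR^{n-1}\to\bR^2,\qquad
 \lim_{t\to-\infty}e^{\kappa t}\hat y(t)\longmapsto\lim_{t\to+\infty}e^{-\kappa't}\hat z(t).
\end{equation}
A change of the origin of time on $\gamma$ multiplies it by a positive number.

\begin{definition}(Transit map)\label{d:transit}\ \\
For $a\in W^s(p)$ such that $A_\gamma\xi(a)\ne0$, we denote by $\alpha_\gamma(a)$ the ray spanned by $A_\gamma\xi(a)$. We identify the ray through $(1,s)$ with the real number $s$.
\end{definition}

The map $\alpha_\gamma$ is $C^1$ and is constant on orbits. Let us show that it has a topological meaning. For $b\in W^u(q)\m\{q\}$, the \emph{broken segment} $[a,\gamma,b]$ is the compact set formed by the forward orbit of $a$, the closure of $\gamma$, and the backward orbit of $b$. We call it \emph{attained} if it is the Hausdorff limit of orbit segments whose initial points tend to $a$ and whose end points tend to $b$.

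\begin{proposition}\label{p:transit}
Suppose that $\alpha_\gamma(a)$ is defined.
\begin{enumerate}
\item[\rm(a)] If $[a,\gamma,b]$ is attained, then $\zeta(b)$ lies on the ray $\alpha_\gamma(a)$.
\item[\rm(b)] There are points $b$ arbitrarily close to $q$ such that $[a,\gamma,b]$ is attained.
\end{enumerate}
\end{proposition}

\begin{proof}
(a). For small $\e>0$ we mark four points on the broken segment:
\begin{itemize}
\item $m_1$ on the orbit of $a$, near $p$, with $|y|=\e$;
\item $m_2$ on $\gamma$, near $p$, with $|v|=\e$;
\item $m_3$ on $\gamma$, near $q$, with $|v'|=\e$;
\item $m_4$ on the orbit of $b$, near $q$, with $|z|=\e$.
\end{itemize}
The function $F$ is injective on the broken segment and decreases along orbits. Hence the $j$-th approximating segment contains, in this order, points $m_i^j$ tending to $m_i$. For large $j$ it stays in the box at $p$ between $m_1^j$ and $m_2^j$, and in the box at $q$ between $m_3^j$ and $m_4^j$. We may take $m_2^j=(y_j,v(m_2))$, where $0\ne y_j\to0$, and $m_3^j=X^T(m_2^j)$, where $m_3=X^T(m_2)$.

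After passing to a subsequence, $y_j/|y_j|$ has a limit $\omega_\e$. By Lemma \ref{l:radial}(b), $\omega_\e$ is within $2C\e$ of the direction of $y(m_1)$. Thus $\omega_\e\to\xi(a)/|\xi(a)|$ as $\e\to0$.

We have $z(m_3^j)=L_\e y_j+O(|y_j|^2)$, where the linear map $L_\e$ is given by the variational equation from $m_2$ to $m_3$. By \eqref{eq:A}, suitable positive multiples of $L_\e$ converge to $A_\gamma$ as $\e\to0$. So for small $\e$ we have $L_\e\omega_\e\ne0$, and the direction of $z(m_3^j)$ converges to that of $L_\e\omega_\e$.

By Lemma \ref{l:radial}(b) at $q$, the direction of $z(m_4)$ is within $2C\e$ of that of $L_\e\omega_\e$. When $\e\to0$, these two directions tend to those of $\zeta(b)$ and of $A_\gamma\xi(a)$, respectively. This proves (a).

(b). We may assume that $a=(y,0)$ lies inside the box at $p$. Consider the orbits through $(y,v_j)$, where $v_j\to0$ has the sign of $v$ on $\gamma$. They pass near $p$ and then follow $\gamma$. For a fixed small $\e$, the above computation shows that, along a subsequence, they reach points $m_3^j\to m_3$ with $z(m_3^j)\ne0$. They then pass near $q$ and reach $\{|z|=\e\}$ after a time which tends to infinity, so that $v'\to0$ at these last points. A subsequence of these points converges to some $b\in W^u(q)$ with $|z(b)|=\e$, and $[a,\gamma,b]$ is attained.
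\end{proof}

\begin{corollary}\label{c:eta}
Let $X'$ be another gradient field, with saddles $p',q'$ of the same kind and transit maps $\alpha'$. Let $H$ be an orbit embedding of $(O,X)$ into $X'$ such that $H(p)=p'$ and $H(q)=q'$. There is a map $\eta$ from rays to rays such that
\begin{equation}\label{eq:eta}
 \alpha'_{H(\gamma)}(H(a))=\eta\bigl(\alpha_\gamma(a)\bigr)
\end{equation}
for every orbit $\gamma\subset O$ from $p$ to $q$ and every $a\in W^s(p)$ whose forward orbit lies in $O$, provided that both transit maps are defined.
\end{corollary}

\begin{proof}
The map $H$ sends orbits leaving $q$ to orbits leaving $q'$, and this defines $\eta$. It also sends attained broken segments contained in $O$ to attained broken segments. Apply Proposition \ref{p:transit} to $X$, and its part (a) to $X'$.
\end{proof}

What matters for us is that $\eta$ does not depend on $\gamma$.

\section{A condition for rigidity}\label{s:relay}

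\subsection{Relays}\label{ss:relay}

Let $n\ge4$. We fix the intervals $J=[-1,\frac32]$ and $I=[\frac1{10},\frac9{10}]$.

\begin{definition}(Relay)\label{d:relay}\ \\
A \emph{relay} of $X=-\grad_gF$ consists of non-degenerate critical points $p,q,o_0,o_1$ of indices $1,2,3,3$, of adapted coordinates at $p$ and $q$, and of two arcs $a_0,a_1$, subject to the following conditions.
\begin{enumerate}
\item[(R1)] The point $p$ is radial on the stable side, $q$ is radial on the unstable side, and both orbits $\gamma_+,\gamma_-$ which leave $p$ end at $q$. We write $A_\pm$ and $\alpha_\pm$ for the associated maps.
\item[(R2)] For $i=0,1$, the arc $a_i$ is a $C^1$ map from a neighbourhood of $J$ to $W^u(o_i)\cap W^s(p)$. Along it these two manifolds are transverse, and $\alpha_+,\alpha_-$ are defined, real-valued, and have independent differentials on $TW^s(p)$. Moreover $\alpha_+(a_i(s))=s$.
\item[(R3)] The functions $\varphi_i(s):=\alpha_-(a_i(s))$ satisfy: on $J$, the differences
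\[ \varphi_0(s)-\tfrac34s,\qquad \varphi_1(s)-\tfrac12(s+1) \]
and their first derivatives are less than $\frac1{100}$ in absolute value.
\end{enumerate}
The \emph{support} of the relay is the compact set formed by the four critical points, the orbits $\gamma_\pm$, and the orbits through $a_0(J)\cup a_1(J)$.
\end{definition}

The intersections in (R2) are surfaces, so they are locally swept out by the orbits through the arcs. The functions $\varphi_i$ depend only on these orbits, and we may slide the arcs along the flow.

\smallskip

Condition (R1) amounts to finitely many equations. For pairs $(g,F)$ close to one which has a relay, the four critical points persist, and we define
\[ \Phi(g,F)=(\Phi_p,\Phi_q,\Phi_+,\Phi_-)\in\bR^d,\qquad d=\tfrac12n(n-1)+5, \]
as follows. The components $\Phi_p$ and $\Phi_q$ are the traceless parts of the Hessians of $F$ on $T_pW^s(p)$ and on $T_qW^u(q)$, in orthonormal frames depending smoothly on the data. The components $\Phi_\pm\in\bR^2$ are the $z$-coordinates of the points where the two orbits leaving $p$ meet fixed cross-sections near $q$. Then (R1) holds exactly when $\Phi=0$.

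We say that functions $\chi_1,\dots,\chi_d$ \emph{unfold} the relay if the map $c\mapsto\Phi(g,F+\sum c_i\chi_i)$ has invertible derivative at $c=0$.

\begin{lemma}\label{l:dep}
Consider smooth finite-parameter families $(g_\nu,F_\nu)$ whose members are close to a pair which has a relay.
\begin{enumerate}
\item[\rm(a)] The map $\nu\mapsto\Phi(g_\nu,F_\nu)$ is smooth, and it depends continuously on the family in the $C^\infty$ topology.
\item[\rm(b)] If $\Phi$ vanishes on the family, then every member has a relay. The functions $\varphi_i^\nu(s)$ are $C^1$ in $(s,\nu)$, and they depend continuously, in the $C^1$ topology, on such a family.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the stable manifold theorem with parameters: hyperbolic zeros, and compact parts of their invariant manifolds, depend smoothly on $\nu$ and continuously on the family in the $C^\infty$ topology. We choose the coordinates $(y,v)$ and $(z,v')$ by writing the local invariant manifolds as graphs in the original coordinates and straightening them. This rule involves only the field in the two boxes, and has the same kind of dependence. Part (a) follows.

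For (b), the integral \eqref{eq:xi} converges exponentially, and so do the limits in \eqref{eq:A}, by \eqref{eq:var} and its analogue at $q$. The estimates are uniform for nearby families. One differentiation with respect to $\nu$ multiplies them at most by a polynomial in $|t|$, because $M(0,0)=0$ for all $\nu$. Hence $\xi$ and $A_\pm$, and therefore $\alpha_\pm$, are $C^1$ jointly with $\nu$, and depend continuously on the family in the $C^1$ topology.

We place the arcs on a fixed level hypersurface slightly above $p$. There they are defined by transverse intersections and by the regular equation $\alpha_+=s$. The implicit function theorem continues them, with the asserted dependence. The remaining conditions in (R2) and (R3) are open.
\end{proof}

\subsection{The rigidity theorem}\label{ss:thm}

We use the maximum norm on $\bR^N$, and the associated operator norms.

\begin{theorem}\label{t:rigid}
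Let $X_w=-\grad_gF_w$, $w\in(\bR^N,0)$, be a smooth family such that $X_0$ has a relay and $\Phi(g,F_w)=0$ for all $w$. Suppose that there are $s_1,\dots,s_N\in[-\frac34,-\frac12]$ such that, at $w=0$,
\begin{equation}\label{eq:cond}
\left\{
\begin{aligned}
\ &\|\partial_w\varphi_0^w(s)\|<\tfrac1{100}\ \mbox{ for } s\in I,\qquad
   \|\partial_w\varphi_1^w(s)\|<\tfrac1{100}\ \mbox{ for } s\in J,\\
\ &\bigl\|\partial_w\bigl(\varphi_0^w(s_1),\dots,\varphi_0^w(s_N)\bigr)-\mathrm{Id}\bigr\|<\tfrac12 .
\end{aligned}
\right.
\end{equation}
Let $O$ be a relatively compact open neighbourhood of the support of the relay. Then the restriction of the family to any small enough cube centred at $0$ is rigid on $O$.
\end{theorem}

\begin{proof}
Take the cube so small that all its members have relays with support in $O$, and that \eqref{eq:cond} holds at all its points. Let $w_j\to w$ and $H_j$ be as in Definition \ref{d:rigid}. Fix a large $j$, and write $w'=w_j$ and $H=H_j$.

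Since $H$ is close to the inclusion, it sends the four critical points and the orbits $\gamma_\pm$ of $X_w$ to the corresponding ones of $X_{w'}$. For $s\in[-\frac34,1]$, the point $H(a_i^w(s))$ is close to $a_i^w(s)$, uniformly in $s$, and it lies on an orbit of $X_{w'}$ from $o_i$ to $p$. By Remark \ref{r:embedded} and (R2), this is the orbit through $a_i^{w'}(s')$ for some $s'\in J$.

We apply \eqref{eq:eta} twice. For $\gamma_+$ it gives $s'=\eta(s)$. For $\gamma_-$ it then gives
\begin{equation}\label{eq:conj}
 \eta\bigl(\varphi_i^w(s)\bigr)=\varphi_i^{w'}\bigl(\eta(s)\bigr),\qquad s\in[-\tfrac34,1],\quad i=0,1.
\end{equation}

Let $\tau=|w-w'|/100$. By \eqref{eq:cond}, we have $|\varphi_0^{w'}-\varphi_0^w|\le\tau$ on $I$ and $|\varphi_1^{w'}-\varphi_1^w|\le\tau$ on $J$. By (R3), the derivatives in $s$ of all these functions lie between $0.49$ and $0.76$.

\smallskip
\noindent\underline{Step 1.} Let $E=\sup_I|\eta(s)-s|$, which is finite since $\eta(I)\subset J$. By (R3),
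\[ \varphi_0^w(I)\supset[0.085,\,0.665],\qquad \varphi_1^w(I)\supset[0.56,\,0.94]. \]
So every $t\in I$ is of the form $\varphi_i^w(s)$ with $s\in I$. By \eqref{eq:conj},
\[ |\eta(t)-t|\le|\varphi_i^{w'}(\eta(s))-\varphi_i^{w'}(s)|+|\varphi_i^{w'}(s)-\varphi_i^w(s)|\le0.76\,E+\tau . \]
Taking the supremum over $t$, we get $E\le5\tau$.

\smallskip
\noindent\underline{Step 2.} Let $s\in[-\frac34,0]$. Then $\varphi_1^w(s)\in I$, and \eqref{eq:conj} yields
\[ 0.49\,|\eta(s)-s|\le|\varphi_1^{w'}(\eta(s))-\varphi_1^{w'}(s)|
 =|\eta(\varphi_1^w(s))-\varphi_1^{w'}(s)|\le E+\tau . \]
Hence $|\eta(s)-s|\le13\tau$ on $[-\frac34,0]$.

\smallskip
\noindent\underline{Step 3.} Both $s_l$ and $\varphi_0^w(s_l)$ lie in $[-\frac34,0]$. By \eqref{eq:conj} and Step 2,
\[ |\varphi_0^{w'}(s_l)-\varphi_0^w(s_l)|
 \le|\varphi_0^{w'}(s_l)-\varphi_0^{w'}(\eta(s_l))|+|\eta(\varphi_0^w(s_l))-\varphi_0^w(s_l)|\le23\tau . \]
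By the second line of \eqref{eq:cond}, the maximum over $l$ of the left hand side is at least $\frac12|w-w'|=50\tau$. Therefore $\tau=0$, that is, $w'=w$.
\end{proof}

Condition \eqref{eq:cond} can be met for every $N$, without changing the metric.

\begin{lemma}\label{l:bumps}
Let $-\grad_gF$ have a relay. For every $N$ there are smooth compactly supported functions $\psi_1,\dots,\psi_N$ such that $F_w=F+\sum w_l\psi_l$ satisfies the hypotheses of Theorem \ref{t:rigid}.
\end{lemma}

\begin{proof}
We slide the arcs into the local stable manifold inside the box at $p$. Choose distinct $s_1,\dots,s_N\in[-\frac34,-\frac12]$. On the backward orbit of $a_0(s_l)$ choose a point $x_l$ outside the boxes at $p$ and $q$.

The function $\psi_l$ will be supported in a small flow box around $x_l$. We take it disjoint from the two boxes, from $\gamma_\pm$, and from the closures of the orbits through $a_0(I)$, $a_1(J)$ and $a_0(s_m)$, $m\ne l$. Then for small $w$ we have $\Phi(g,F_w)=0$, and the maps $\alpha_\pm$ on the local stable manifold of $p$ are unchanged. So are $\varphi_0$ on $I$ and $\varphi_1$ on $J$, which gives the first line of \eqref{eq:cond}.

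For the second line we compute a Melnikov integral. Let $a=a_0(s_l)$. The form $d\alpha_--\varphi_0'(s_l)\,d\alpha_+$ on $T_aW^s(p)$ is non-zero by (R2), and it vanishes on $T_aW^s(p)\cap T_aW^u(o_0)$. It thus extends to a non-zero covector $\ell$ at $a$ which vanishes on $T_aW^u(o_0)$. For $t\le0$, let $\ell_t$ be its transport to $X^ta$ by the linearized flow.

Let $\dot a$ be the derivative of $a_0^w(s_l)$ with respect to $w_m$ at $w=0$. It is tangent to $W^s(p)$ and $d\alpha_+(\dot a)=0$, hence $\ell(\dot a)=d\alpha_-(\dot a)$. A small local unstable manifold of $o_0$ does not depend on $w$. By variation of constants we get
\[ \frac{\partial\varphi_0^w(s_l)}{\partial w_m}\Big|_{w=0}=\ell(\dot a)
 =-\int_{-\infty}^0\ell_t\bigl(\grad_g\psi_m(X^ta)\bigr)\,dt . \]
This vanishes if $m\neq l$.

In the flow box at $x_l$, the covectors $\ell_t$ are the differentials of a linear function $\sigma$ of the transverse coordinates, which vanishes on the orbit. Take $\psi_l=\rho\sigma$, where $\rho\ge0$ is a bump function with $\rho(x_l)>0$. For $m=l$ the integral becomes $\int\rho\,|\ell_t|_g^2\,dt>0$. After multiplying each $\psi_l$ by a constant, the matrix of derivatives is the identity.
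\end{proof}

\section{The polynomial model}\label{s:model}

Seen at a small scale, every metric is almost Euclidean. We therefore need a relay for the Euclidean metric.

\begin{proposition}\label{p:model}
For every $n\ge4$ there are polynomials $P,P_1,\dots,P_d$ on $\bR^n$ such that, for the Euclidean metric, $-\grad P$ has a relay which is unfolded by $P_1,\dots,P_d$.
\end{proposition}

\begin{proof}
We first construct smooth functions with these properties. Write the first two coordinates of $\bR^n$ as $(2+y_1)(\cos\theta,\sin\theta)$ with $y_1>-2$, and denote the others by $y_2,\dots,y_{n-1}$. Let $S(\theta)$ be a smooth $2\pi$-periodic symmetric matrix of size $n-1$, equal to the identity near $\theta=0$ and to $\mathrm{diag}(-1,-1,1,\dots,1)$ near $\theta=\pi$. Let
\[ F=\cos\theta+\tfrac12\langle S(\theta)y,y\rangle-\tfrac13(y_1^3+y_2^3+y_3^3). \]
The field $-\grad F$ is
\[ \dot\theta=\frac{\sin\theta-\frac12\langle S'(\theta)y,y\rangle}{(2+y_1)^2},\qquad
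 \dot y=-S(\theta)y+(y_1^2,y_2^2,y_3^2,0,\dots,0). \]

\smallskip
\noindent\underline{Condition (R1).} The circle $\{y=0\}$ is invariant. It contains the critical point $p$ at $\theta=0$, of index $1$, and the critical point $q$ at $\theta=\pi$, of index $2$. They are radial on the required sides, and the two half-circles are the orbits $\gamma_\pm$. The coordinates $(y,\theta)$ are adapted at $p$. At $q$ we take $z=(y_1,y_2)$ and $v'=(\theta-\pi,y_3,\dots,y_{n-1})$.

\smallskip
\noindent\underline{The choice of $S$.} Along $\gamma_\pm$ the variational equation is $\frac{d}{dt}\hat y=-S\hat y$. Start with a matrix $S$ which vanishes on an interval in the middle of each half-circle. On such an interval, replace it by a sum of constant symmetric matrices multiplied by bump functions with disjoint supports. The transition matrix across the interval then becomes an arbitrary product of exponentials of symmetric matrices.

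These products fill the group $GL^+_{n-1}(\bR)$, because the symmetric matrices generate its Lie algebra. Since $n-1\ge3$, every $2\times(n-1)$ matrix of rank two consists of the first two rows of an element of this group. We can therefore prescribe $A_+$ and $A_-$ independently among the surjective maps. We choose
\begin{align*}
 A_+\xi&=\bigl(\xi_1+\xi_2+\xi_3,\ 2\xi_1-2\xi_2-2\xi_3\bigr),\\
 A_-\xi&=\bigl(\xi_1+\xi_2+\xi_3,\ \tfrac12(3\xi_1-3\xi_2-\xi_3)\bigr).
\end{align*}
The three linear forms which occur here are independent. So $d\alpha_+$ and $d\alpha_-$ are independent wherever $\xi_1+\xi_2+\xi_3>0$.

\smallskip
\noindent\underline{Conditions (R2) and (R3).} The hypersurface $\{\theta=0\}$ is invariant. On it we have $\dot y_i=-y_i+y_i^2$ for $i\le3$, and thus $\xi_i=y_i/(1-y_i)$. Let $o_0$ and $o_1$ be its points $y=e_1+e_2$ and $y=e_1+e_3$. They are non-degenerate critical points of index $3$.

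The square $\{\theta=0,\ 0<y_1,y_2<1,\ y_3=\cdots=y_{n-1}=0\}$ is filled by orbits from $o_0$ to $p$. Near it, $W^s(p)=\{\theta=0\}$ and $W^u(o_0)=\{y_3=\cdots=y_{n-1}=0\}$, and these are transverse. On the square,
\[ \alpha_+=2\,\frac{\xi_1-\xi_2}{\xi_1+\xi_2},\qquad \alpha_-=\tfrac34\,\alpha_+ . \]
On the analogous square for $o_1$, in the variables $y_1,y_3$, we find
\[ \alpha_+=2\,\frac{\xi_1-\xi_3}{\xi_1+\xi_3},\qquad \alpha_-=\tfrac12(\alpha_++1). \]
In both cases $\alpha_+$ parametrizes the orbits by the interval $(-2,2)\supset J$. We have thus obtained a relay, with $\varphi_0(s)=\frac34s$ and $\varphi_1(s)=\frac12(s+1)$.

\smallskip
\noindent\underline{The unfolding.} Consider first the perturbations $\frac12\rho(\theta)\langle Ty,y\rangle$, where $T$ is symmetric and traceless. Here either $\rho$ is a cut-off function at $\theta=0$, or $\rho$ is a cut-off function at $\theta=\pi$ and $T$ involves only $y_1,y_2$. They change $\Phi_p$, respectively $\Phi_q$, by $T$. They keep the circle invariant, so they leave $\Phi_\pm$ equal to zero.

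Consider next $c\,\rho(\theta)y_i$ for $i=1,2$. Here $\rho\ge0$ is a bump function supported in an interval of one open half-circle on which $S=S(\pi)$, before the box at $q$. These perturbations do not affect the Hessians, nor the other half-circle. They add $-c\rho(\theta)$ to $\dot y_i$. The derivative of the corresponding $\Phi_\pm$ with respect to $c$ is therefore a non-zero multiple of $e_i$.

Altogether we get functions $\chi_1,\dots,\chi_d$ which unfold the relay.

\smallskip
\noindent\underline{Approximation.} We cut off $F$ and the $\chi_i$ away from the support of the relay, so that they become smooth on $\bR^n$. We then approximate them by polynomials $\widetilde P$ and $P_i$, in the $C^\infty$ topology on a large closed ball. By Lemma \ref{l:dep}(a), the map $c\mapsto\Phi(\widetilde P+\sum c_iP_i)$ has a zero $c^*$ close to $0$, at which its derivative is invertible. By Lemma \ref{l:dep}(b), the polynomial $P=\widetilde P+\sum c_i^*P_i$ has the required relay.
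\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $P,P_1,\dots,P_d$ as above, and an open ball $B$ centred at $0$ which contains the support of the relay. Let $r$ be larger than the degrees of all these polynomials.

Given $k$, let $N=k+1$, and let $\psi_1,\dots,\psi_N$ be given by Lemma \ref{l:bumps} for $P$. Consider on $\overline B$, with the Euclidean metric, the family
\begin{equation}\label{eq:family}
 P+\sum_ic_iP_i+\sum_lw_l\psi_l ,\qquad |c|\le1,\ |w|\le1 .
\end{equation}
Near the origin of the parameters, $\Phi$ vanishes for $c=0$ and $\partial\Phi/\partial c$ is invertible. By Lemma \ref{l:dep} and the implicit function theorem, \eqref{eq:family} has an open neighbourhood $\mathcal N$, in the $C^\infty$ space of families of metrics and potentials, with the following property. For each family in $\mathcal N$, the equation $\Phi=0$ has a smooth solution $c=c(w)$ for $w$ near $0$, with $|c(w)|\le1$. The resulting $w$-family has relays with support in $B$, and it satisfies the open condition \eqref{eq:cond}.

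Choose polynomials $\Psi_l$ so close to the $\psi_l$ that the family $P+\sum c_iP_i+\sum w_l\Psi_l$ lies in $\mathcal N$. Let $D$ be the maximum of $r$ and of the degrees of the $\Psi_l$. So far nothing depends on $f$ or $g$.

Let now $f$ and $g$ be as in the statement. A linear change of coordinates preserves the space of polynomials of degree at most $D$, so we may assume that $g$ is Euclidean at $0$. Let $g_\e$ be the metric with coefficients $g_{ij}(\e x)$, and let $R_\e(x)=\e^{-r}f(\e x)$. As $\e\to0$, the metric $g_\e$ tends to the Euclidean one in $C^\infty(\overline B)$. Since $j^rf(0)=0$, the function $R_\e$ tends to $0$ in $C^\infty(\overline B)$. For small $\e$, the family
\[ R_\e+P+\sum c_iP_i+\sum w_l\Psi_l, \]
with the metric $g_\e$, therefore lies in $\mathcal N$. Let $c^\e(w)$ be the corresponding solution of $\Phi=0$. By Theorem \ref{t:rigid}, the resulting $w$-family is rigid on $B$, over every small enough cube centred at $0$.

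The homothety $x\mapsto\e x$ carries these fields to constant positive multiples of the fields $-\grad_gf_{\lambda(w)}$, where
\[ f_{\lambda(w)}(x)=f(x)+\e^r\Bigl(P+\sum c_i^\e(w)P_i+\sum w_l\Psi_l\Bigr)(x/\e). \]
These are members of \eqref{eq:poly}, and they form a family which is rigid on $\e B$. The coefficients coming from $P$ and the $P_i$ are $O(\e)$, by the choice of $r$. For fixed $\e$, those coming from the $\Psi_l$ are as small as we wish if the cube is small. Since $N>k$, Proposition \ref{p:crit} concludes the proof.
\end{proof}

\section{Examples}\label{s:examples}

The first example illustrates Theorem \ref{t:main}. The second one proves Theorem \ref{t:three}. It uses a degeneracy of infinite codimension instead of a relay.

\begin{example}\label{ex:fermat}
Let $n\ge4$ and $f=x_1^m+\cdots+x_n^m$, where $m>r(n)$ is even. The Milnor number is $(m-1)^n$. For any metric, $-\grad_gf$ has the simplest possible phase portrait, since all nearby orbits converge to the origin. It has nevertheless no versal family with finitely many parameters, and this remains so after adding to $f$ any terms of higher order.
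\end{example}

\begin{example}\label{ex:three}
Let $f=x^3+y^3-xz^2+x_4^2+\cdots+x_n^2$, with $n\ge3$. The cubic form in $x,y,z$ has an isolated complex critical point, so the Milnor number is $2^3=8$. For $\e>0$ consider
\[ F=f-3\e^2(x+y)+z\,b(x,y), \]
where $b\ge0$ is smooth and has compact support in the open square $\Pi=(-\e,\e)^2$. We regard $\Pi$ as a subset of the $(x,y)$-plane in $\bR^n$. The Euclidean field $-\grad F$ is
\[ \dot x=3(\e^2-x^2)+z^2-zb_x,\quad \dot y=3(\e^2-y^2)-zb_y,\quad \dot z=2xz-b,\quad \dot x_i=-2x_i . \]
The corners $p=(-\e,-\e)$ and $q=(\e,\e)$ of $\Pi$ are non-degenerate critical points. The local unstable manifold of $p$ is the $(x,y)$-plane, and the local stable manifold of $q$ is $\{z=0\}$.

For $b=0$ the square is filled by orbits from $p$ to $q$. We label by $s\in(-1,1)$ the orbit through $(\e s,0)$, so that $s$ is a smooth function on $\Pi$. Let now $b=\beta(s)\rho(y)$, where $\beta\ge0$ is supported in $[0,\frac12]$, and $\rho\ge0$ is non-zero with compact support in $(-\e,\e)$. The orbits leaving $p$ keep their labels near $p$. We claim that
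\begin{equation}\label{eq:zeros}
 \mbox{the orbit with label $s$ ends at $q$ if and only if } \beta(s)=0 .
\end{equation}
Indeed, if $\beta(s)=0$, then the unperturbed orbit is still an orbit. Conversely, along an orbit from $p$ to $q$ we have $z=0$ for $|t|$ large, while $z\exp(-\int2x\,dt)$ is non-increasing. So $z$ and $b$ vanish along the whole orbit. It is therefore an unperturbed orbit, and $\beta(s)=0$.

We now encode a point $w\in W=[-1,1]^N$ in the zero set of $\beta$. Let $(l_i,t_i)_{i\ge1}$ be an enumeration of $\{1,\dots,N\}\times\bQ$. Let $I_i=[4^{-i},2\cdot4^{-i}]$, with midpoint $m_i$. Choose smooth non-negative functions $\beta_i$ and $e$ which are positive exactly on the interior of $I_i$ and on $(0,\infty)$, respectively. Set
\[ \beta_w(s)=\sum_{i\ge1}\delta_i\,\beta_i(s)\bigl((s-m_i)^2+e(w_{l_i}-t_i)\bigr), \]
where the $\delta_i>0$ decrease so fast that the sum is smooth in $(s,w)$. The support of $\beta_w$ is $\{0\}\cup\bigcup I_i$ for every $w$. Moreover, $\beta_w$ has a zero in the interior of $I_i$ exactly when $w_{l_i}\le t_i$.

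The resulting family $X_w$ is rigid on $O=B(0,2\e)$. To see this, let $H$ be an orbit embedding of $(O,X_w)$ into $X_{w'}$ which is close enough to the inclusion. It fixes $p$ and $q$, and its image contains $\overline\Pi$ by a degree argument. By Remark \ref{r:embedded}, it induces on the labels a continuous injection $\eta:[-\frac12,\frac34]\to(-1,1)$ which is close to the identity, hence increasing.

Applying \eqref{eq:zeros} to $H$ and to $H^{-1}$, we see that $\beta_w(s)=0$ if and only if $\beta_{w'}(\eta(s))=0$. So $\eta$ maps $\{0\}\cup\bigcup I_i$ onto itself. Being increasing, it maps each $I_i$ onto itself. It follows that $w_l\le t$ if and only if $w'_l\le t$, for all $l$ and all rational $t$. Thus $w=w'$.

Finally, take a sequence of values $\e\to0$, and for each of them a sufficiently small function $\rho$. We obtain families of potentials $F^j_w$, $w\in W$, which converge to $f$ in the $C^\infty$ topology in all the variables, and whose gradients are rigid on balls shrinking to $0$. Let $\chi_j(\tau)$ be bump functions with disjoint supports in $(0,1)$ and with $\chi_j(2^{-j})=1$. After replacing $(F^j)$ by a subsequence which converges fast enough,
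\[ f_{\tau,w}=f+\sum_j\chi_j(\tau)\,(F^j_w-f) \]
is a smooth deformation of $f$. Small cubes centred at $w=0$ in the slices $\tau=2^{-j}$ satisfy the hypothesis of Proposition \ref{p:crit}. This deformation is therefore not induced from any family with fewer than $N$ parameters. Since $N$ is arbitrary, Theorem \ref{t:three} is proved.
\end{example}

\end{document}
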